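\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\GG}{\mathscr G}
\newcommand{\PP}{\mathscr P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\df}{\mathop{}\!\mathrm d}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
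\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Real}{Re}

\title[Periods along closed geodesics of a fixed length]{Periods of automorphic forms along closed geodesics of a fixed length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be a Maa\ss{} or holomorphic cusp form for $\Gamma_0(N)$. We prove that the integrals of $\phi$ along the closed geodesics of one given length $\ell$, divided by $\sqrt\ell$, follow a Gaussian law as $\ell\to\infty$. No average over $\ell$ is taken and no length is excluded. Every moment is evaluated with all its lower order terms and an error $\exp(-\ell^{1-o(1)})$.

This refines Duke's theorem to a central limit theorem, and is the analogue for closed geodesics of the Mazur--Rubin conjecture on modular symbols with a fixed denominator. The main step is a quantitative mixing property of all orders for the geodesic flow restricted to these geodesics. The proof needs small split primes, which come from the recent zero-free half-plane for Dirichlet $L$-functions.
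\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\phi$ be a cusp form for $\Gamma=\Gamma_0(N)$. Our subject is the distribution of the periods
\[
 I_\phi(C):=\int_C\phi
\]
as $C$ runs through a finite set of geodesics of $\Gamma\backslash\HH$.

Two families of geodesics are of arithmetic interest. A geodesic of the first family joins $\infty$ to a rational number $a/q$. Its length between fixed horocycles is $2\log q+O(1)$, and its period is essentially the central value of the $L$-series of $\phi$ twisted by $\e^{2\pi ina/q}$. A geodesic of the second family is closed. It comes from a matrix in $\Gamma$ of some trace $t\ge3$, its length $\ell$ is given by
\[
 2\cosh(\ell/2)=t,
\]
and its period is tied to central $L$-values over $\Q(\sqrt{t^2-4})$. In both families a length $\ell$ is shared by about $\e^{\ell/2}$ geodesics, and the formulae for $L$-values involve one length at a time.

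Write $\Omega_t$ for the set of oriented primitive closed geodesics of trace $t$. Call $t\geq 3$ \emph{admissible} if it is the trace of an element of $\Gamma$; for $N=1$ this is no restriction.

\begin{problem}\label{pb}
Show that the values $\{I_\phi(C),\ C\in\Omega_t\}$ obey a central limit theorem as $t\to\infty$ through all admissible traces.
\end{problem}

The following neighbouring statements are known.
\begin{itemize}
\item For additive twists, on average over $q\le Q$, the Gaussian law is due to Petridis--Risager \cite{PR} in weight $2$ and to Nordentoft \cite{Nor} in even weight. Bettin, Drappeau and Lee \cite{BDL} extended it to Maa\ss{} forms and non-cuspidal forms on cofinite groups with cusps. They point out that neither the spectral nor the dynamical method reaches a single denominator.
\item For weight $2$ modular symbols with a single denominator, the Gaussian law was conjectured by Mazur and Rubin \cite{MR} and recently proved by T.~Kim and J.~Lee \cite{KL}.
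\item For closed geodesics, on average over the length, central limit theorems in the compact case go back to Lalley \cite{Lal}; see also \cite{CS}. On the modular surface, Constantinescu and Nordentoft \cite{CN} showed that almost all periods of a Maa\ss{} cusp form are non-zero, again on average over the length.
\item For closed geodesics of a single discriminant, Duke's theorem \cite{Duk} (see also \cite{ELMV}) gives the mean value of the periods.
\end{itemize}

The proof in \cite{KL} cuts the geodesic in two halves, governed by $a/q$ and $\bar a/q$, and decorrelates them by expansion in $\SL(2,\Z/q\Z)$. A closed geodesic has no such description, and as far as we know even the variance in Problem~\ref{pb} had not been evaluated. We solve the problem.

\begin{theorem}\label{th:main}
Let $\phi\ne0$ be a cusp form for $\Gamma_0(N)$ of one of the following kinds:
\begin{enumerate}
\item[(a)] a real-valued Maa\ss{} form of weight $0$;
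\item[(b)] $\phi=y^{k/2}f$, with $f$ holomorphic of even weight $k\ge2$.
\end{enumerate}
Let $\sigma_\phi>0$ be given by \eqref{eq:variance}. As $t\to\infty$ through admissible traces, the multiset
\[
 \Big\{\frac{I_\phi(C)}{\sigma_\phi\sqrt\ell},\ C\in\Omega_t\Big\}
\]
converges, in distribution and with all moments, to a standard real Gaussian in case \emph{(a)} and to a standard complex Gaussian in case \emph{(b)}.
\end{theorem}

Here a standard complex Gaussian has independent real and imaginary parts of variance $1$. Theorem~\ref{th:cum} below is more precise and applies to any bounded Lipschitz observable.

\begin{corollary}\label{cor:nv}
The proportion of $C\in\Omega_t$ with $I_\phi(C)=0$ tends to $0$ as $t\to\infty$ through admissible traces. If $X_0(N)$ has positive genus, the classes $[C]/\sqrt\ell\in H_1(X_0(N),\R)$, $C\in\Omega_t$, converge in distribution to a non-degenerate Gaussian.
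\end{corollary}

The source of the Gaussian behaviour is that distant parts of a geodesic in $\Omega_t$ are independent.

\begin{theorem}\label{th:joint}
Fix $r\geq1$. Choose $C\in\Omega_t$ and a unit tangent vector $x$ along $C$ uniformly at random, and let $x(s)$ be the position of $x$ after time $s$. Let $s_1,\dots,s_r$ depend on $t$ in such a way that their mutual distances in $\R/\ell\Z$ tend to infinity. Then $(x(s_1),\dots,x(s_r))$ equidistributes in the $r$-th power of the unit tangent bundle.
\end{theorem}

For $r=2$ this is the analogue, for shifts along the flow, of the mixing conjecture of Michel and Venkatesh \cite{MV}. For CM points that conjecture was studied in \cite{Kha,BBK} and recently proved, without a rate, by K.-S.~Kim \cite{Kim}. Our argument builds on the method of \cite{Kim}, as detailed in Section~\ref{sec:overview}. A central limit theorem needs every $r$ and a rate better than every power of $\ell$. Both are provided by Theorem~\ref{th:mix}.

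\begin{remark}\label{rmk:Z}
We use the following result of 2026, known as the quasi-Riemann hypothesis \cite{Z}: \emph{there is an absolute constant $\sigma_0<1$ such that no Dirichlet $L$-function vanishes in the half-plane $\Real(s)>\sigma_0$.} As in \cite{Kim}, it serves only to produce split primes (Lemma~\ref{lem:primes}). Our theorems hold independently of \cite{Z} along any sequence of admissible traces for which the conclusion of that lemma is known.
\end{remark}

\begin{remark}
All our results remain true if one keeps only the geodesics whose quadratic form is primitive of discriminant $D=t^2-4$. For $N=1$ these form the narrow class group $H$, and the $r$-th moment of the periods equals
\[
 |H|^{-r}\sum_{\chi_1\cdots\chi_r=1}\ \prod_{i=1}^r\widehat I(\chi_i),\qquad \widehat I(\chi):=\sum_{C\in H}\chi(C)I_\phi(C).
\]
For $D$ fundamental and $\phi$ a Hecke eigenform, Waldspurger's formula expresses $|\widehat I(\chi)|^2$ through the central Rankin--Selberg value attached to $\phi$ and $\chi$; see \cite{Pop}. The case $r=2$ is thus a first moment of these values for an individual real quadratic field.
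\end{remark}

\begin{remark}
Our error terms fall short of a power of $t$, and we do not obtain a local limit theorem or equidistribution of periods in residue classes. The question raised in \cite{BDL} about additive twists on $\GL(3)$ is not addressed here.
\end{remark}

\section{Setting and results}

\subsection{Automorphic forms}
Let $G=\SL(2,\R)$, with a fixed Haar measure, and let $X=\Gamma\backslash G$. The invariant probability measure on $X$, or on any finite cover of $X$, is denoted $\mu$. The geodesic flow is right multiplication by $a_s=\smat{\e^{s/2}&0\\0&\e^{-s/2}}$. We write $g_{ij}$ for the entries of a matrix $g$, and $\|g\|=\max|g_{ij}|$.

A function $F$ on $X$, or on a finite cover, is \emph{$R$-regular} if
\[
 |F(x)|\le1,\qquad |F(xg)-F(x)|\le R\,\|g-\Id\|\qquad\text{for all }x\text{ and all }g\in G.
\]
In that case $F(\cdot\,a_s)$ is $R\e^{|s|}$-regular. For a product, the constants $R$ add.

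To $\phi$ as in Theorem~\ref{th:main} we attach the function on $X$
\[
 F_\phi(g)=\begin{cases}\phi(gi)&\text{in case (a)},\\ i^{k/2}f(gi)(g_{21}i+g_{22})^{-k}&\text{in case (b)}.\end{cases}
\]
It has mean zero, and by cuspidality it is a constant multiple of a $1$-regular function. In case (a) we write the Laplace eigenvalue as $s_\phi(1-s_\phi)$. With $\|\phi\|$ the Petersson norm, we put
\begin{equation}\label{eq:variance}
 \sigma_\phi^2=\frac{\|\phi\|^2}{\Vol(\Gamma\backslash\HH)}\times
 \begin{cases}
 \dfrac{\Gamma(\frac{s_\phi}2)^2\,\Gamma(\frac{1-s_\phi}2)^2}{2\pi\,\Gamma(s_\phi)\Gamma(1-s_\phi)}&\text{in case (a)},\\[3ex]
 \dfrac{\sqrt\pi\,\Gamma(\frac k2)}{\Gamma(\frac{k+1}2)}&\text{in case (b)}.
 \end{cases}
\end{equation}

\subsection{Closed geodesics and periods}
For admissible $t$ put $D=t^2-4$ and $\theta=\e^{\ell/2}$. Then $\theta+\theta^{-1}=t$, $\theta-\theta^{-1}=\sqrt D$, and $D$ is not a square. The set
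\[
 \GG_t:=\{x\in X:\ xa_\ell=x\}
\]
is a finite union of closed orbits, and $\Omega_t$ is the set of those of period exactly $\ell$. If $\Gamma h\in\GG_t$, then $\gamma=ha_\ell h^{-1}$ belongs to $\Gamma$ and has trace $t$. It is determined by the form $Q_\gamma=[\gamma_{21},\gamma_{22}-\gamma_{11},-\gamma_{12}]$, of discriminant $D$. Let $\GG_t^*\subset\GG_t$ be the part where this form is primitive.

From now on $\GG$ stands for either $\GG_t$ or $\GG_t^*$, and $\Omega$ for the set of orbits of period $\ell$ in $\GG$. The period of a function $F$ along the orbit of $x\in\GG$ is
\[
 I_F(x):=\int_0^\ell F(xa_s)\df s,
\]
and $I_\phi:=I_{F_\phi}$. For $k=2$ this is the modular symbol $\int_z^{\gamma z}f(w)\df w$.

\subsection{Probability space}
We view $\Gamma h\in X$ as the unimodular lattice $\Lambda=\Z^2h$ together with the cyclic subgroup of $\Lambda/N\Lambda$ generated by $(0,1)h$. The point lies in $\GG_t$ when both are stable under $a_\ell$. Let $\df x$ be arc length on $\GG$, let $V$ be the total length, and let $\nu=V^{-1}\df x$.

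\begin{lemma}\label{lem:size}
We have $t^{1-\eps}\ll V\ll t^{1+\eps}$. The orbits of period less than $\ell$ have total length $O(t^{1/2+\eps})$.
\end{lemma}

\begin{proof}
For $N=1$, sort the forms of discriminant $D$ by their content and apply the class number formula. This gives the upper bound for $\GG_t$ and, with Siegel's theorem, the lower bound for $\GG_t^*$. The upper bound passes to any fixed $N$.

For the lower bound we check that each level one point of $\GG_t^*$ lifts to level $N$. Its lattice is an invertible $\Z[\theta]$-module, so $\Lambda/N\Lambda\simeq\Z[\theta]/N\Z[\theta]$. Since $t$ is admissible, $T^2-tT+1$ has a root $\theta_N$ modulo $N$. Then $\theta-\theta_N$ generates a $\theta$-stable cyclic subgroup of order $N$.

Finally, an orbit of period $\ell/j$ with $j\ge2$ has trace $2\cosh(\ell/2j)\le\sqrt{t+2}$, and $j\ll\log t$.
\end{proof}

In particular $\nu$ is within $O(t^{-1/3})$, in total variation, of the law of a uniform point on a uniformly chosen $C\in\Omega$.

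\subsection{Distribution of values}
For bounded functions $F_1,\dots,F_r$ and $\mathbf s=(0,s_2,\dots,s_r)$, let $\kappa_\mu(\mathbf s)$ and $\kappa_\nu(\mathbf s)$ be the joint cumulants of the variables $F_i(xa_{s_i})$ when $x$ has law $\mu$ and $\nu$ respectively.

\begin{theorem}[Cumulants of periods]\label{th:cum}
Let $F:X\to\R$ be $1$-regular, let $r\ge1$, and take $F_1=\dots=F_r=F$. The integral
\[
 c_r(F):=\int_{\R^{r-1}}\kappa_\mu(\mathbf s)\df s_2\cdots\df s_r
\]
converges absolutely. For $C$ uniform in $\Omega$, the $r$-th cumulant of $I_F(C)$ equals
\[
 c_r(F)\,\ell+O\big(\exp(-\ell/(\log\ell)^{18r^2})\big).
\]
\end{theorem}

Here $c_1(F)=\mu(F)$. Note that the expansion has no constant term. Throughout we write $L:=\log\log t$.

\begin{theorem}[Mixing of all orders]\label{th:mix}
Let $r\ge1$ and $\log t\le R\le\exp(L^{-7r}\log t)$. Let $F_1,\dots,F_r$ be $R$-regular on $X$, and let $s_1,\dots,s_r\in\R/\ell\Z$ have mutual distances at least $L^{7r}\log R$. Then
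\[
 \int\prod_{i=1}^rF_i(xa_{s_i})\df\nu(x)=\prod_{i=1}^r\mu(F_i)+O(R^{-2}).
\]
\end{theorem}

\subsection{Overview}\label{sec:overview}
A prime which splits in $\Q(\sqrt D)$ gives two Hecke translations preserving $\nu$ (Section~\ref{sec:hecke}). If $q$ is a product of $J$ such primes, we may therefore replace the integrand of Theorem~\ref{th:mix} by its average over $2^J$ translates. Section~\ref{sec:ld} shows that, for mean zero functions and well chosen primes, this average is small outside a set of Haar measure about $q^{-1}$ if $r=1$, $q^{-2}$ if $r=2$, and at most about $q^{-11/4}$ if $r\ge3$.

It remains to see that our geodesics cannot concentrate on so small a set. Linnik's basic lemma shows this for one point, and for two points less than half a period apart. For antipodal points it just fails, and Section~\ref{sec:pairs} gains the missing power of $t$ by a Diophantine count. For $r\ge3$, the equidistribution of $r-1$ points bounds the joint density by about $q^2$, which is enough. This induction is carried out in Section~\ref{sec:mix}. Sections~\ref{sec:cum} and~\ref{sec:var} deduce the limit theorems.

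Three ideas are taken from \cite{Kim}. The first is the average over opposite translations, with each prime chosen in turn through a Rankin--Selberg bound for the symmetric square. The second is the passage from Haar measure to the packet by counting collisions. The third is to organize that count by cross pairings, a tangent lattice and a square condition, which \cite{Kim} credits in part to Kim, Wieser and Yang. We add a quantitative large deviation estimate for any number of factors, using primes of size $(\log t)^{O(1)}$, the count for antipodal shifts, and the induction on $r$. The grouping of times into clusters in Section~\ref{sec:cum} follows Bj\"orklund and Gorodnik \cite{BG}.

\subsection*{Notations}
Implied constants may depend on $N$, $r$ and $\eps$, and $t$ is large in terms of these. The number $\eps>0$ is arbitrarily small and may change from one occurrence to the next. We fix $\delta=10^{-3}$ and $\eta=10^{-4}$.

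\section{Translations at split primes}\label{sec:hecke}

\subsection{The primes}
Let $B\ge10^4$ be a large absolute constant, let $P=(\log t)^B$, and let $\PP$ be the set of primes $p\in(P,2P]$ with $(\frac Dp)=1$.

\begin{lemma}\label{lem:primes}
We have $|\PP|\ge P/(3\log P)$.
\end{lemma}

\begin{proof}
The character $(\frac D\cdot)$ is not principal. By the result quoted in Remark~\ref{rmk:Z} and the explicit formula,
\[
 \sum_{p\le y}\Big(\frac Dp\Big)\log p\ll y^{\sigma_0}\log^2(Dy).
\]
This is $o(P)$ for $y\le2P$ once $B(1-\sigma_0)>2$. Since $D$ has $O(\log t)$ prime factors, the prime number theorem completes the proof.
\end{proof}

\subsection{The covers}
A \emph{level} is a product $m\le t$ of distinct primes of $\PP$. Let $\Gamma[m]$ be the group of elements of $\Gamma$ which are diagonal modulo $m$, and let $X[m]=\Gamma[m]\backslash G$. Then
\[
 \Vol X[m]\asymp\prod_{p\mid m}p(p+1)\asymp m^2.
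\]
A point $\Gamma[m]h$ is a point of $X$ together with, for each $p\mid m$, an ordered pair of distinct lines in $\Lambda/p\Lambda$, spanned by $(1,0)h$ and $(0,1)h$. We label these lines $+$ and $-$.

For $p\in\PP$ with $p\nmid m$, define
\[
 \pi_p^\pm:X[mp]\to X[m]
\]
as follows. Replace $\Lambda$ by the preimage of the line $\pm$ at $p$, rescale by $p^{-1/2}$, and transport the structure at $Nm$ through the inclusion. These maps commute with $G$, so they preserve $\mu$. In the tree at $p$, the points $\pi_p^-x$ and $\pi_p^+x$ are the ends of a path of length two. Hence
\begin{equation}\label{eq:Sp}
 \int_{X[mp]}f_1(\pi_p^+x)\overline{f_2(\pi_p^-x)}\df\mu(x)=\langle S_pf_1,f_2\rangle\qquad(f_1,f_2\in L^2(X[m])),
\end{equation}
where $S_p$ is the Hecke operator averaging over the $p(p+1)$ sublattices with cyclic quotient of order $p^2$.

For each $p\in\PP$ fix a root $\theta_p$ of $T^2-tT+1$ modulo $p$. We lift $x\in\GG$ to $X[m]$ by taking as its lines at $p$ the eigenlines of $a_\ell$ for $\theta_p$ and $\theta_p^{-1}$. The lift commutes with the flow, and we keep the notation $x$, $\GG$, $\nu$ for the lifted objects. Thus
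\begin{equation}\label{eq:diag}
 \Gamma[m]h\in\GG\quad\Longrightarrow\quad ha_\ell h^{-1}\equiv\smat{\theta_p&0\\0&\theta_p^{-1}}\pmod p\quad\text{for all }p\mid m.
\end{equation}

\begin{lemma}\label{lem:inv}
Both maps $\pi_p^\pm$ send the measure $\nu$ on $X[mp]$ to the measure $\nu$ on $X[m]$.
\end{lemma}

\begin{proof}
The sublattice is stable under $a_\ell$, and the inclusion commutes with $a_\ell$. So the subgroup at $N$ stays stable, and the eigenlines at primes dividing $m$ keep their eigenvalues. The content of the form is prime to $p$, and is unchanged because the two lattices agree away from $p$. We get two maps $\GG\to\GG$ commuting with the flow. Now $\Lambda\otimes\Z_p$ is the sum of two eigenlines, and each map multiplies one of them by $p$. The maps are therefore inverse to each other, and preserve arc length.
\end{proof}

\subsection{Spectral bounds}
The group $\Gamma[m]$ is conjugate to $\Gamma_0(Nm^2)$. The orthogonal complement of the constants in $L^2(X[m])$ therefore decomposes into cuspidal and unitary Eisenstein representations $\pi$ with trivial central character. If $\lambda_\pi(p)$ is the normalized Hecke eigenvalue, then $S_p$ acts on $\pi$ by
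\[
 S_p(\pi)=\frac{p(\lambda_\pi(p)^2-1)-1}{p(p+1)}.
\]
Call $\pi$ \emph{high} if it is cuspidal with Casimir eigenvalue of absolute value larger than $t^{100}$.

\begin{lemma}\label{lem:spec}
For every such $\pi$ and all $p\in\PP$, $p\nmid m$, we have $|S_p(\pi)|\le P^{-3/4}$. If $\pi$ is not high, then
\[
 \sum_{p\in\PP,\ p\nmid m}|S_p(\pi)|^2\ll|\PP|\,P^{-2}\log t.
\]
\end{lemma}

\begin{proof}
The first claim follows from $|\lambda_\pi(p)|\le2p^{7/64}$ \cite{KS}. The second is clear if $\pi$ is Eisenstein or dihedral, since then $|\lambda_\pi(p)|\le2$.

Otherwise $\Pi=\mathrm{Sym}^2\pi$ is cuspidal on $\GL(3)$ \cite{GJ}. It has analytic conductor $t^{O(1)}$, and $\lambda_\Pi(p)=\lambda_\pi(p)^2-1$. The series $-\frac{L'}{L}(s,\Pi\times\widetilde\Pi)$ has non-negative coefficients, and at $s=1+u$ with $0<u\le1$ it is at most $1/u+O(\log t)$ \cite[Section~2]{ST}. Taking $u=1/\log P$ gives
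\[
 \sum_{p\in\PP,\ p\nmid m}|\lambda_\pi(p)^2-1|^2\ll\frac P{\log P}\log t,
\]
and we conclude by Lemma~\ref{lem:primes}.
\end{proof}

\section{A large deviation estimate}\label{sec:ld}

Let $F_1,\dots,F_r$ be functions on $X[m_0]$, and let $m_0q$ be a level, with $q=p_1\cdots p_J$. For $\omega\in\{\pm\}^J$ let $\pi^\omega:X[m_0q]\to X[m_0]$ be the composite of the maps $\pi_{p_j}^{\omega_j}$; their order is immaterial. On $X[m_0q]^r$ define
\[
 \cA_q(x_1,\dots,x_r):=2^{-J}\sum_\omega\prod_{i=1}^rF_i(\pi^\omega x_i).
\]
With $\pi_p^\pm$ acting on all coordinates at once, we have
\begin{equation}\label{eq:rec}
 \cA_{qp}=\tfrac12\big(\cA_q\circ\pi_p^++\cA_q\circ\pi_p^-\big).
\end{equation}
Put $e_1=1$, $e_2=2$, and $e_r=11/4$ for $r\ge3$.

\begin{proposition}\label{prop:ld}
Let $R\ge\log t$ and $R^{L^6}\le Q\le t^{1/2}$. Let $m_0\le R$ be a level, and let $F_1,\dots,F_r$ be $t^2$-regular functions of mean zero on $X[m_0]$. Then there is a level $m_0q$ with $Q\le q\le2PQ$ such that
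\[
 \mu^{\otimes r}\big(|\cA_q|>R^{-2}\big)\le Q^{-e_r+\delta}.
\]
\end{proposition}

\begin{proof}
We begin with a weak bound which holds in each variable separately. Suppose that $q$ has $j$ prime factors. By \eqref{eq:Sp}, $\langle F_i\circ\pi^\omega,F_i\circ\pi^{\omega'}\rangle$ equals $\langle\prod S_p\,F_i,F_i\rangle$, the product being over the primes at which $\omega$ and $\omega'$ differ. By Lemma~\ref{lem:spec}, whatever the values of the other variables,
\begin{equation}\label{eq:fibre}
 \int|\cA_q|^2\df\mu(x_i)\le\Big(\frac{1+P^{-3/4}}2\Big)^j\le(2/3)^j.
\end{equation}

Put $w=L^4$, $j_0=\lceil L^2\rceil$ and $\xi=(\log t)^5P^{-e_r}$. We choose distinct primes $p_1,p_2,\dots$ in $\PP$, not dividing $m_0$, so that $q_j=p_1\cdots p_j$ satisfies, for $j\ge j_0$,
\begin{equation}\label{eq:ind}
 \mu^{\otimes r}(|\cA_{q_j}|>\tau)\le\xi^{j-j_0}\tau^{-w}\qquad\text{for all }\tau>0.
\end{equation}
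Since $|\cA_q|\le1$, the first $j_0$ primes can be arbitrary. Note that $q_{j_0}\le\e^{O(L^3)}<Q$. Assume that \eqref{eq:ind} holds for some $j\geq j_0$ with $q_j<Q$. Write $\cA=\cA_{q_j}$ and $\Theta=\xi^{j-j_0}$. Then $j\le\log t$ and $\Theta\ge P^{-3j}\ge t^{-2}$.

\smallskip
\emph{Step 1: level sets.} Let $\tau_b=\e^{-b/w}$. For integers $0\le b\le wj/50$ let $f_b=\psi_b(|\cA|)$, where $\psi_b$ is $0$ on $[0,\tau_{b+1}]$, is $1$ on $[\tau_b,\infty)$, and is linear in between. The function $f_b$ is $t^3$-regular in each variable. By \eqref{eq:ind} and \eqref{eq:fibre},
\begin{equation}\label{eq:fb}
 \|f_b\|_2^2\le\|f_b\|_1\le\Theta\e^{b+1},\qquad \int f_b\df\mu(x_i)\le(2/3)^j\tau_{b+1}^{-2}\le P^{-10}.
\end{equation}
The last inequality uses $j\ge L^2$ and $\log P=BL$.

Let $f_b^0$ be obtained from $f_b$ by projecting away, in every variable, the constants and the high representations. By \eqref{eq:fb}, the projection of $f_b$ on the constants in one variable has squared norm at most $P^{-10}\Theta\e^{b+1}$. On a high representation, $t^{100}\|v\|^2$ is bounded by a constant times the sum of the squared norms of the derivatives of $v$ along a fixed basis of the Lie algebra. So the projection of $f_b$ on the high representations in one variable has squared norm $O(t^{-94})$. Altogether
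\begin{equation}\label{eq:rest}
 \|f_b-f_b^0\|_2^2\ll P^{-10}\Theta\e^b.
\end{equation}

\smallskip
\emph{Step 2: choice of the prime.} Let $p$ run through the primes of $\PP$ not dividing $m_0q_j$; there are at least $|\PP|/2$ of them. If none of $\pi_1,\dots,\pi_r$ is high, Lemma~\ref{lem:spec} and the Cauchy--Schwarz inequality give
\[
 \sum_p\prod_{i=1}^r|S_p(\pi_i)|\ll|\PP|P^{-e_r}\log t.
\]
On the space containing the $f_b^0$, this bounds the norm of $\sum_p\zeta_pS_p^{\otimes r}$ for any $|\zeta_p|\le1$. Hence
\[
 \sum_p|\langle S_p^{\otimes r}f_b^0,f_{b'}^0\rangle|\ll|\PP|P^{-e_r}(\log t)\,\Theta\e^{(b+b')/2}.
\]
There are at most $(\log t)^3$ pairs $(b,b')$, and $S_p^{\otimes r}$ is a contraction commuting with the projections. Using \eqref{eq:rest} and averaging over $p$, we find a prime $p=p_{j+1}$ with
\begin{equation}\label{eq:choice}
 \sum_{b,b'}\e^{-(b+b')/2}\langle S_p^{\otimes r}f_b,f_{b'}\rangle\ll(\log t)^4P^{-e_r}\Theta.
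\end{equation}
All terms of this sum are non-negative.

\smallskip
\emph{Step 3: the recursion.} The bound \eqref{eq:ind} for $j+1$ is trivial unless $\xi\Theta<\tau^w<1$. Since $\xi\Theta\ge P^{-3j}$, we may assume $\e^{-j/100}\le\tau<1$. Put $u=|\cA\circ\pi_p^+|$ and $v=|\cA\circ\pi_p^-|$. By \eqref{eq:rec}, $|\cA_{q_{j+1}}|>\tau$ implies $u+v>2\tau$.

The set where $\max(u,v)>(1+L^{-2})\tau$ has measure at most
\[
 2(1+L^{-2})^{-w}\Theta\tau^{-w}\le P^{-10}\Theta\tau^{-w}.
\]
Outside this set, $u+v>2\tau$ forces $u$ and $v$ to lie within $L^{-2}\tau$ of $\tau$, and then
\[
 uv\ge u(2\tau-u)\ge(1-1/w)\tau^2.
\]
Choose $b,b'$ with $\tau_b\le u<\tau_{b-1}$ and $\tau_{b'}\le v<\tau_{b'-1}$. They lie in $[0,wj/50]$, and the last display gives $\e^{(b+b')/2}\ll\tau^{-w}$. At the point considered, $f_b\circ\pi_p^+=f_{b'}\circ\pi_p^-=1$. By \eqref{eq:Sp} and \eqref{eq:choice}, such points have measure $O((\log t)^4P^{-e_r}\Theta\tau^{-w})$. This proves \eqref{eq:ind} for $j+1$.

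\smallskip
Stop at the first $J$ with $q_J\ge Q$, and take $\tau=R^{-2}$. We have $P^{J-j_0}=Q^{1+o(1)}$, $\xi=P^{-e_r+5/B}$ and $R^{2w}=Q^{o(1)}$. Since $5/B<\delta$, the proposition follows.
\end{proof}

\section{Estimates on close pairs}\label{sec:pairs}

\subsection{Geodesics which are close at one place}
A \emph{close pair of level $m$} is a triple $(x,x',g)$ with $x,x'\in\GG$, $\|g-\Id\|\le1/10$, and $xg=x'$ in $X[m]$. Its \emph{invariant} is $n=Dg_{12}g_{21}$, so that $|n|<D$. The next two lemmas are a form of Linnik's basic lemma.

\begin{lemma}\label{lem:inv-n}
The invariant of a close pair of level $m$ is an integer divisible by $m^2$. For each $n$,
\[
 \iint\#\{g:(x,x',g)\text{ is a close pair of invariant }n\}\df x\df x'\ll
 \begin{cases}V&(n=0),\\ t^\eps(n,D)^{1/2}&(n\ne0).\end{cases}
\]
\end{lemma}

\begin{proof}
Write $x=\Gamma[m]h$ and $h'=hg$, and put $\gamma=ha_\ell h^{-1}$, $\gamma'=h'a_\ell h'^{-1}$. Then
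\[
 \det(\gamma-\gamma')=2-\tr(a_\ell ga_{-\ell}g^{-1})=Dg_{12}g_{21}=n.
\]
By \eqref{eq:diag} we have $\gamma\equiv\gamma'\pmod m$, so $m^2\mid n$.

For the bound we may take $m=1$. If $n=0$, then $\gamma$ and $\gamma'$ agree on a non-zero rational row vector $v$. They have the same characteristic polynomial, so they also agree on $v\gamma$, which is independent of $v$. Hence $\gamma=\gamma'$ and $g=a_u$ with $|u|\le1$, which gives $O(V)$.

Let $n\ne0$. The pair $(Q_\gamma,Q_{\gamma'})$ is a representation of the non-degenerate binary form $[D,2D+4n,D]$ by the ternary form given by the discriminant. By \cite[Proposition~3.4]{ELMV}, a fixed non-degenerate integral ternary form represents a non-degenerate form $[c_1,c_2,c_3]$ in $O(c\max|c_i|^\eps)$ ways up to integral automorphisms, where $c^2$ is the largest square dividing $c_1,c_2,c_3$. So $(\gamma,\gamma')$ lies in one of $O(t^\eps(n,D)^{1/2})$ orbits of $\Gamma$.

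Fix $(\gamma,\gamma')$. Then $h=\pm h_0a_u$ and $h'=\pm h_0'a_{u'}$ for fixed $h_0,h_0'$, and $\df x\df x'=\df u\df u'$. The condition $g_{11}\asymp1$ confines $u-u'$ to an interval of bounded length. The conditions $|g_{12}|,|g_{21}|\le1$ and $|g_{12}g_{21}|\ge1/D$ confine $u+u'$ to an interval of length $O(\log t)$.
\end{proof}

For $0<\rho\le1/100$ and $s\ge0$ let
\[
 \cB(\rho,s):=\{g\in G:\ \|g-\Id\|\le\rho,\ |g_{21}|\le\rho\e^{-s}\}.
\]
This set is symmetric and has volume $\asymp\rho^3\e^{-s}$, and $\cB(\rho,s)^2\subset\cB(3\rho,s)$. Its elements satisfy $\|a_{-s}ga_s-\Id\|\le\rho$.

\begin{lemma}\label{lem:linnik}
Let $x$ have law $\nu$ on $X[m]$, and let $g$ be independent and uniform in $\cB=\cB(\rho,s)$. The density $\Phi$ of $xg$ with respect to $\mu$ satisfies
\[
 \|\Phi\|_2^2\ll t^\eps\rho^{-3}(1+m^2\e^s/t).
\]
\end{lemma}

\begin{proof}
We have $\Phi(y)=\frac{\Vol X[m]}{\Vol\cB}\int\#\{g\in\cB:xg=y\}\df\nu(x)$. Evaluating this at an independent copy of $xg$ and taking expectations,
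\[
 \|\Phi\|_2^2\le\frac{\Vol X[m]}{V^2\Vol\cB}\iint\#\{g\in\cB(3\rho,s):xg=x'\}\df x\df x'.
\]
The close pairs counted here have $|n|\le D\e^{-s}$ and $m^2\mid n$. Since $(m,D)=1$ and $\sum_{1\le n\le y}(n,D)\ll t^\eps y$, Lemma~\ref{lem:inv-n} bounds the double integral by $O(V+t^\eps D\e^{-s}m^{-2})$. We conclude by Lemma~\ref{lem:size}.
\end{proof}

For $x\in X$ put $\hgt(x)=\min\{\|h\|:x=\Gamma h\}$, and pull this function back to the covers. By reduction theory $\mu(\hgt>Y)\ll Y^{-2}$. Lemma~\ref{lem:linnik} with $m=1$, $s=0$, $\rho=1/100$ and the Cauchy--Schwarz inequality then give
\begin{equation}\label{eq:cusp}
 \nu(\hgt>Y)\ll t^\eps Y^{-1}.
\end{equation}
An integral matrix close to $\Id$ equals $\Id$. So if $\rho\hgt(x)^2$ is less than a small absolute constant, then
\begin{equation}\label{eq:inj}
 g\mapsto xg\quad\text{is injective on }\cB(3\rho,0).
\end{equation}

\subsection{Geodesics which are close at two antipodal places}
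In this subsection $m$ is a level with $t^{0.49}\le m\le t^{1/2}$, and $Z=t^{1+2\eta}$.

\begin{proposition}\label{prop:anti}
Let $(1-\eta)\log t\le s\le\ell/2$. Consider the pairs $(x,x')\in\GG^2$ for which there are $g,\tilde g$ such that both $(x,x',g)$ and $(xa_s,x'a_s,\tilde g)$ are close pairs of level $m$. They have measure $O(t^{1.01+2\eta})$ with respect to $\df x\df x'$.
\end{proposition}

For $m$ near $t^{0.49}$, one of the two conditions alone would give $t^{1.02+\eps}$. The gain comes from the following constraint on the two invariants.

\begin{lemma}\label{lem:eqs}
In the situation of Proposition~\ref{prop:anti}, let $n,\tilde n$ be the invariants. There are integers $y,z,z',U$ of absolute value at most $Z$ such that, with $W=z+z'-ty$,
\begin{equation}\label{eq:system}
 n\tilde n=U^2-tUW+W^2,\qquad n+\tilde n=zz'-y^2-yU-D,\qquad m^2\mid U,\,W,\,n,\,\tilde n.
\end{equation}
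\end{lemma}

\begin{proof}
Write $x=\Gamma[m]h$ and $xa_s=\Gamma[m]\tilde h$. The matrices
\[
 A_+=ha_s\tilde h^{-1},\qquad A_-=ha_{s-\ell}\tilde h^{-1}
\]
belong to $\Gamma$. Define $A'_\pm\in\Gamma$ in the same way from $hg$ and $\tilde h\tilde g$. Consider the integers
\[
 y=\tr(A_+'A_+^{-1}),\quad y'=\tr(A_-'A_-^{-1}),\quad z=\tr(A_+'A_-^{-1}),\quad z'=\tr(A_-'A_+^{-1}),
\]
and put $U=y'-y$. Each of these traces has the form $\tr(ga_u\tilde g^{-1}a_{-v})$ with $u,v\in\{s,s-\ell\}$. Set
\[
 \alpha_+=g_{11}\tilde g_{22},\quad\alpha_-=g_{22}\tilde g_{11},\quad\beta_+=-g_{21}\tilde g_{12}\e^s,\quad\beta_-=-g_{12}\tilde g_{21}\e^{-s}.
\]
Multiplying out,
\begin{align*}
 y&=\alpha_++\alpha_-+\beta_++\beta_-,& z&=\alpha_+\theta+\alpha_-\theta^{-1}+\beta_+\theta^{-1}+\beta_-\theta,\\
 y'&=\alpha_++\alpha_-+\beta_+\theta^{-2}+\beta_-\theta^2,& z'&=\alpha_+\theta^{-1}+\alpha_-\theta+\beta_+\theta^{-1}+\beta_-\theta.
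\end{align*}
All four are $O(\e^{\ell-s})=O(t^{1+\eta})$. These formulae give
\[
 U-\theta^{\pm1}W=D\beta_\pm,\qquad zz'-yy'=D(\alpha_+\alpha_--\beta_+\beta_-).
\]
Since $D^2\beta_+\beta_-=n\tilde n$ and $D^2\alpha_+\alpha_-=(D+n)(D+\tilde n)$, the two equations in \eqref{eq:system} follow.

It remains to show that $m^2$ divides $U$ and $W$. Put $\gamma=A_+A_-^{-1}=ha_\ell h^{-1}$ and $\tilde\gamma=A_-^{-1}A_+=\tilde ha_\ell\tilde h^{-1}$, and define $\gamma',\tilde\gamma'$ likewise. By \eqref{eq:diag}, $m$ divides $\gamma'-\gamma$ and $\tilde\gamma'-\tilde\gamma$. With $T_\pm=A'_\pm A_+^{-1}$, it follows that $m^2$ divides
\[
 \tr\big((\gamma'-\gamma)A'_\pm(\tilde\gamma'-\tilde\gamma)A_+^{-1}\big)=\tr\big(\gamma'^2T_\pm-2\gamma'T_\pm\gamma+T_\pm\gamma^2\big).
\]
Using $\gamma+\gamma^{-1}=\gamma'+\gamma'^{-1}=t\Id$, the right-hand side equals $2U-tW$ for the sign $+$ and $tU-2W$ for the sign $-$. These two linear forms have determinant $D$, which is prime to $m$.
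\end{proof}

\begin{lemma}\label{lem:dioph}
There is a set $\cN\subset\Z$ with $|\cN|\ll t^{1+3\eta}$ such that every integer solution of \eqref{eq:system} with $|y|,|z|,|z'|,|U|\le Z$ has $n\in\cN$ or $\tilde n\in\cN$.
\end{lemma}

\begin{proof}
There are $O(Z/m^2)$ values of $U$. The triple $\mathbf v=(y,z,z')$ lies in
\[
 \cV:=\{\mathbf v\in\Z^3:\ z+z'\equiv ty,\ \ zz'-y^2\equiv D\pmod{m^2}\}.
\]
Eliminating $z'$ gives $y^2-tyz+z^2\equiv-D\pmod{m^2}$. The left-hand side is a product of two independent linear forms modulo $m^2$, and $D$ is a unit. So $\cV$ consists of at most $m^2$ classes modulo $m^2$, and has $O(Z^3m^{-4})$ points in $[-2Z,2Z]^3$.

If $\mathbf v\in\cV$, the condition $\mathbf v+m\mathbf w\in\cV$ amounts to two homogeneous linear congruences on $\mathbf w$ modulo $m$. Thus $\cV$ is a disjoint union of cosets of lattices of index at most $m^5$ in $\Z^3$. By Minkowski's theorem each of these lattices has a non-zero vector $\mathbf e$ with coordinates at most $m^{5/3}\le t^{5/6}$ in absolute value. Let $H=\lfloor t^{1/6}\rfloor$, and partition each coset into \emph{blocks}
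\[
 \{\mathbf v_0+j\mathbf e:\ 0\le j<H\}.
\]
A block which meets $[-Z,Z]^3$ lies in $[-2Z,2Z]^3$. The number of relevant pairs formed by a value of $U$ and a block is therefore $O(Z^4m^{-6}H^{-1})$.

Fix such a pair. Then $y,z,z',W$ are affine functions of $j$. The right-hand sides of the equations in \eqref{eq:system} become polynomials $\Pi(j)$ and $\Sigma(j)$ of degree at most $2$. The polynomial $\Delta=\Sigma^2-4\Pi$ has integer coefficients of size $t^{O(1)}$, and at a solution $\Delta(j)=(n-\tilde n)^2$. There are three cases.

\smallskip
\emph{Case 1: $\Delta$ is not a square in $\Q[j]$.} If $\Delta$ is a constant multiple of a square, then $\Delta(j)$ is a square only at its zeros. Otherwise, for all but $O(\log t)$ primes $\varpi$, the reduction of $\Delta$ modulo $\varpi$ is not a constant multiple of a square. By Weil's bound, $\Delta(j)$ is then a non-residue for at least $\varpi/3$ classes $j$ modulo $\varpi$, when $\varpi$ is large. The large sieve \cite[Chapter~7]{IK} with the primes $\varpi\le H^{1/2}$ leaves $O(H^{1/2}\log H)$ values of $j$. Each determines $\{n,\tilde n\}$, and we put these numbers in $\cN$.

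\smallskip
In the remaining cases $\Delta$ is a square. Then $\Sigma=N_1+N_2$ and $\Pi=N_1N_2$ with $N_1,N_2\in\Q[j]$, and $\{n,\tilde n\}=\{N_1(j),N_2(j)\}$.

\smallskip
\emph{Case 2: $N_1$ or $N_2$ is constant.} We put this constant in $\cN$ if it is an integer. Cases 1 and 2 together contribute to $|\cN|$ at most
\[
 O\big(Z^4m^{-6}H^{-1/2}\log H\big)=O\big(t^{4+8\eta-2.94-1/12}\log t\big)=O(t).
\]

\smallskip
\emph{Case 3: $N_1$ and $N_2$ both have degree $1$.} Then $W$ is not constant and $\Pi$ has a rational zero. The form $U^2-tUW+W^2$ is anisotropic over $\Q$, so $U=0$. Hence $N_1=cW$ and $N_2=W/c$ for some $c\in\Q^\times$. With $b=c+1/c$, the identity $\Sigma=bW$ reads
\[
 (z-b)(z'-b)=y^2-tby+D+b^2
\]
in $\Q[j]$. As a polynomial in $y$, the right-hand side has discriminant $D(c-1/c)^2$. If $c\ne\pm1$, it has no rational zero. Then neither has $z-b$ nor $z'-b$ as a function of $j$, so $z$ and $z'$ are constant, and so is $y$. This contradicts the fact that $W$ is not constant.

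Thus $c=\pm1$, $n=\tilde n=c(z+z'-ty)$, and
\[
 (z-2c)(z'-2c)=(y-ct)^2.
\]
By the divisor bound this equation has $O(Z^{1+\eps})$ integer solutions in $[-Z,Z]^3$ altogether. We put the corresponding values of $n$ in $\cN$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:anti}]
By Lemmas~\ref{lem:eqs} and~\ref{lem:dioph}, one of the two invariants lies in $\cN$. We may assume that $\cN$ consists of multiples of $m^2$ in $(-D,D)$. Arc length is invariant under the flow, so Lemma~\ref{lem:inv-n} applies at either place. By the Cauchy--Schwarz inequality the measure is
\[
 \ll V+t^\eps\sum_{0\ne n\in\cN}(n,D)^{1/2}\ll V+t^\eps|\cN|^{1/2}(D/m^2)^{1/2}\ll t^{1.01+2\eta}.\qedhere
\]
\end{proof}

\section{Mixing of all orders}\label{sec:mix}

We prove Theorem~\ref{th:mix} by induction on $r$, in a stronger form: \emph{the functions $F_i$ may be defined on $X[m_0]$, for any level $m_0\le R$.}

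Write $F_i=\mu(F_i)+2F_i'$, where $F_i'$ is $R$-regular of mean zero. By expanding the product and using the statement for fewer factors, we may assume when convenient that all $F_i$ have mean zero. For any level $m=m_0q$, Lemma~\ref{lem:inv} gives
\begin{equation}\label{eq:start}
 \Big|\int\prod_iF_i(xa_{s_i})\df\nu\Big|=\Big|\int\cA_q(xa_{s_1},\dots,xa_{s_r})\df\nu\Big|\le2R^{-2}+\nu(\cE),
\end{equation}
where
\[
 \cE:=\{x\in\GG:\ |\cA_q(xa_{s_1},\dots,xa_{s_r})|>2R^{-2}\}.
\]
We take $q$ from Proposition~\ref{prop:ld} and let $E\subset X[m]^r$ be the set where $|\cA_q|>R^{-2}$. The task is to deduce $\nu(\cE)\ll R^{-2}$ from the bound for $\mu^{\otimes r}(E)$. Note that $R^{L^6}=t^{o(1)}$ throughout.

\subsection{One point, or two points which are not antipodal}
Let $F_1,F_2$ be $R$-regular, with any means, and let $\log t\le R\le\exp(L^{-7}\log t)$. Let $0\le s\le(1-\eta)\log t$ and $F(x)=F_1(x)F_2(xa_s)$. We claim that
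\begin{equation}\label{eq:one}
 \nu(F)=\mu(F)+O(R^{-2}).
\end{equation}

Apply Proposition~\ref{prop:ld} and \eqref{eq:start} to the single $t^2$-regular function $\frac12(F-\mu(F))$, with $s_1=0$ and $Q=t^{\eta/3}$. Then $m^2\e^s\le t$. Take $\rho=R^{-4}$. For $g\in\cB(\rho,s)$ we have $|F(xg)-F(x)|\le2R\rho\le R^{-2}$, and the same holds for $\cA_q$. Hence $\cE\,\cB(\rho,s)\subset E$. By Lemma~\ref{lem:linnik},
\[
 \nu(\cE)\le\|\Phi\|_2\,\mu(E)^{1/2}\ll t^\eps Q^{-(1-\delta)/2}\ll R^{-2},
\]
which proves \eqref{eq:one}. Taking $F_2=1$ settles the case $r=1$.

By Selberg's spectral gap and the decay of matrix coefficients \cite{CHH}, we have, uniformly in $m_0$,
\[
 \mu(F)=\mu(F_1)\mu(F_2)+O(R^2\e^{-s/5}).
\]
For $r=2$ we may assume, by symmetry and flow invariance, that $s_1=0$ and $L^{14}\log R\le s_2=s\le\ell/2$. So \eqref{eq:one} settles this case when $s\le(1-\eta)\log t$.

\subsection{Two antipodal points}
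Let $r=2$ and $(1-\eta)\log t\le s\le\ell/2$, with $F_1,F_2$ of mean zero. Take $Q=t^{0.49}$, so that $t^{0.49}\le m\le t^{0.49+o(1)}$, and take $\rho=t^{-3\eta}$. Let $\GG'$ be the set of $x\in\GG$ such that $x$ and $xa_s$ have height at most $t^\eta$. By \eqref{eq:cusp}, its complement has $\nu$-measure $O(t^{-\eta/2})$.

Let $\Phi$ be the density on $X[m]^2$ of the image of $\nu|_{\GG'}$ under $x\mapsto(xg,xa_s\tilde g)$, where $g,\tilde g$ are independent and uniform in $\cB(\rho,0)$. As in the proof of Lemma~\ref{lem:linnik},
\[
 \|\Phi\|_2^2\ll\frac{m^4}{\rho^6V^2}\iint_{\GG'\times\GG'}\#\{(g,\tilde g)\in\cB(3\rho,0)^{\times2}:\ xg=x',\ xa_s\tilde g=x'a_s\}\df x\df x'.
\]
By \eqref{eq:inj} the integrand is $0$ or $1$. Proposition~\ref{prop:anti} and Lemma~\ref{lem:size} give
\[
 \|\Phi\|_2^2\ll t^{1.96+18\eta-2+1.01+2\eta+\eps}\ll t^{0.973}.
\]
On the other hand $\mu^{\otimes2}(E)\le Q^{-2+\delta}\le t^{-0.979}$. Since $2R\rho\le R^{-2}$, the point $(xg,xa_s\tilde g)$ lies in $E$ whenever $x\in\cE$. Hence
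\[
 \nu(\cE)\ll t^{-\eta/2}+\|\Phi\|_2\,\mu^{\otimes2}(E)^{1/2}\ll t^{-\eta/2}+t^{-0.003}\ll R^{-2}.
\]
This completes the case $r=2$.

\subsection{Three or more points}
Let $r\ge3$, with all $F_i$ of mean zero. Take
\[
 Q=R^{L^6},\qquad R'=Q^{3r},\qquad\rho=R^{-4}.
\]
Then $m=Q^{1+o(1)}\le R'$ and $L^{7(r-1)}\log R'\le L^{7r}\log R$. So the theorem for at most $r-1$ factors applies on $X[m]$, at the times $s_i$, with $R'$ in place of $R$.

Let $\psi\ge0$ be a function on $G$ of integral $1$, supported in $\cB(\rho,0)$, of size $O(\rho^{-3})$ and with Lipschitz constant $O(\rho^{-4})$. For $x,y\in X[m]$ put
\[
 K(x,y)=\Vol X[m]\sum_{g:\,xg=y}\psi(g).
\]
This kernel has mean $1$ in each variable. Let $x$ have law $\nu$, and let $g_1,\dots,g_r$ be independent with density $\psi$. The random point $\mathbf y=(xa_{s_i}g_i)_{i\le r}$ has density
\[
 \Phi(y_1,\dots,y_r)=\int\prod_{i=1}^rK(xa_{s_i},y_i)\df\nu(x).
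\]
If $x\in\cE$ then $\mathbf y\in E$, because $rR\rho\le R^{-2}$.

Suppose that $\hgt(y)\le R$. By \eqref{eq:inj}, $K(\cdot,y)$ is bounded by some $K_0\asymp m^2\rho^{-3}=Q^{2+o(1)}$, and $K(\cdot,y)/K_0$ is $O(\rho^{-1})$-regular, hence $R'$-regular. If all the $y_i$ have height at most $R$, we bound the last factor by $K_0$ and apply the induction hypothesis to the others:
\[
 \Phi(y_1,\dots,y_r)\le K_0\big(1+O(K_0^{r-1}/R'^2)\big)\le2K_0.
\]

The function $x\mapsto\int\psi(g)\mathbf 1_{\hgt(xg)>R}\df g$ is also $O(\rho^{-1})$-regular, and has mean $O(R^{-2})$. By the case of one factor, the probability that some coordinate of $\mathbf y$ has height above $R$ is $O(R^{-2})$. Therefore
\[
 \nu(\cE)\le2K_0\,\mu^{\otimes r}(E)+O(R^{-2})\ll Q^{2-11/4+2\delta}+R^{-2}\ll R^{-2}.
\]
This completes the proof of Theorem~\ref{th:mix}.\qed

\section{Proofs of the main statements: cumulants}\label{sec:cum}

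Fix $r$ and $1$-regular functions $F_1,\dots,F_r$ on $X$. Write $|\mathbf s|=\max|s_i|$, and put
\[
 \Delta_j=L^{-(7r+1)j}\log t\qquad(1\le j\le r+1).
\]

\begin{lemma}\label{lem:cum}
Let $\mathbf s=(0,s_2,\dots,s_r)$.
\begin{enumerate}
\item[(i)] If $|\mathbf s|\le\Delta_1$, then $\kappa_\nu(\mathbf s)=\kappa_\mu(\mathbf s)+O(\e^{-\Delta_1})$.
\item[(ii)] If $\Delta_1/2\le|\mathbf s|\le\ell/2$, then $\kappa_\nu(\mathbf s)\ll\e^{-\Delta_{r+1}}$.
\item[(iii)] If $|\mathbf s|\ge3$, then $\kappa_\mu(\mathbf s)\ll\exp\big(-|\mathbf s|/(\log|\mathbf s|)^{9r^2}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A joint cumulant is a fixed polynomial in the expectations of the subproducts of $\prod_iF_i(xa_{s_i})$. In (i) each subproduct is $\e^{2\Delta_1}$-regular, and we apply Theorem~\ref{th:mix} with one factor.

For (ii), the points $s_i$ cut $\R/\ell\Z$ into $r$ arcs, one of which is longer than $\Delta_1$. So for some $1\le j\le r$ no arc has length in $(\Delta_{j+1},\Delta_j]$. Removing the arcs longer than $\Delta_j$ groups the points into clusters of diameter at most $r\Delta_{j+1}$, at mutual distances larger than $\Delta_j$. There are at least two clusters, because $r\Delta_{j+1}<\Delta_1/2$.

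Put $R=\exp(2r\Delta_{j+1})$, so that $L^{7r}\log R\le\Delta_j$. A subproduct within one cluster is an $R$-regular function of $xa_{s_*}$, where $s_*$ is any point of that cluster. By Theorem~\ref{th:mix}, every subproduct has, up to $O(R^{-2})$, the expectation it would have if the points $xa_{s_*}$ of the various clusters were independent with law $\mu$. The joint cumulant vanishes for variables which split into two independent groups, and (ii) follows.

For (iii) we may assume that $|\mathbf s|$ is large. Every $t\equiv2\pmod N$ is admissible, as the matrix $\smat{1&1\\t-2&t-1}$ shows. So we can choose an admissible $t$ with $\Delta_1/2\le|\mathbf s|\le\Delta_1$. Then (i) and (ii) give $\kappa_\mu(\mathbf s)\ll\e^{-\Delta_{r+1}}$. It remains to note that $\Delta_{r+1}\ge|\mathbf s|L^{-8r^2}$ and $L\sim\log|\mathbf s|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cum}]
Absolute convergence follows from Lemma~\ref{lem:cum}(iii). By multilinearity and flow invariance, the $r$-th cumulant of $I_F$ under $\nu$ is
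\[
 \ell\int_{[-\ell/2,\ell/2]^{r-1}}\kappa_\nu(\mathbf s)\df s_2\cdots\df s_r.
\]
Use (i) where $|\mathbf s|\le\Delta_1$ and (ii) elsewhere, and complete the integral of $\kappa_\mu$ by (iii). Since $\ell\sim2\log t$, the total error is $O(\exp(-\ell/(\log\ell)^{18r^2}))$. Finally $|I_F|\le\ell$. By Lemma~\ref{lem:size}, passing from $\nu$ to the uniform measure on $\Omega$ changes the cumulant by $O(\ell^rt^{-1/3})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:joint}]
By Lemma~\ref{lem:size} we may use $\nu$. It suffices to test against products of compactly supported $1$-regular functions $F_i$. Apply Lemma~\ref{lem:cum} to each subset of the indices. All joint cumulants of order at least $2$ tend to $0$, and $\nu(F_i)\to\mu(F_i)$. So the expectation of the product tends to $\prod_i\mu(F_i)$.
\end{proof}

\section{Computation of the variance}\label{sec:var}

\begin{proof}[Proof of Theorem~\ref{th:main}]
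Let $F$ be a real-valued multiple of a $1$-regular function, of mean zero. By Theorem~\ref{th:cum}, the second cumulant of $I_F/\sqrt\ell$ tends to
\[
 c_2(F)=\int_\R\int_XF(x)F(xa_s)\df\mu(x)\df s,
\]
and all the others tend to $0$. So $I_F/\sqrt\ell$ converges, with all moments, to a centred Gaussian of variance $c_2(F)$. We compute this variance, using $\mu(|F_\phi|^2)=\|\phi\|^2/\Vol(\Gamma\backslash\HH)$.

In case (a), the inner integral for $F=F_\phi$ is $\mu(F_\phi^2)$ times the spherical function
\[
 \frac2\pi\int_0^{\pi/2}\big(\e^s\cos^2u+\e^{-s}\sin^2u\big)^{-s_\phi}\df u.
\]
Since $0<\Real(s_\phi)<1$, we may integrate over $s$ first. After a shift in $s$, the result is
\[
 \frac2\pi\int_\R(2\cosh s)^{-s_\phi}\df s\int_0^{\pi/2}(\cos u\sin u)^{-s_\phi}\df u
 =\frac1{2\pi}\,\frac{\Gamma(\frac{s_\phi}2)^2}{\Gamma(s_\phi)}\,\frac{\Gamma(\frac{1-s_\phi}2)^2}{\Gamma(1-s_\phi)}.
\]
This is positive, because $s_\phi$ is real or has real part $1/2$. Hence $c_2(F_\phi)=\sigma_\phi^2$.

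In case (b), $F_\phi$ is an extreme weight vector in a discrete series representation of weight $k$, and $\overline{F_\phi}$ generates the opposite one, which is inequivalent. Therefore
\[
 \int_XF_\phi(xa_s)\overline{F_\phi(x)}\df\mu=\frac{\mu(|F_\phi|^2)}{\cosh(s/2)^k},\qquad\int_XF_\phi(xa_s)F_\phi(x)\df\mu=0.
\]
We have $\int_\R\cosh(s/2)^{-k}\df s=2\sqrt\pi\,\Gamma(\frac k2)/\Gamma(\frac{k+1}2)$. So $c_2(\Real(\bar\zeta F_\phi))=|\zeta|^2\sigma_\phi^2$ for every complex $\zeta$, and the Cram\'er--Wold device completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nv}]
The first claim holds because the limit law has no atom. Every non-zero linear form on $H_1(X_0(N),\R)$ is given by $\Real\int f(z)\df z$ for a non-zero cusp form $f$ of weight $2$. The second claim thus follows from case (b) and the Cram\'er--Wold device.
\end{proof}

\begin{remark}
For $k=2$ the real part of the period has variance $2\ell\,\|\phi\|^2/\Vol(\Gamma\backslash\HH)$, up to a negligible error. On replacing $\ell$ by $2\log q$, this becomes the leading term of the variance of modular symbols in \cite{PR,BDL,KL}. The two families of geodesics have the same variance per unit length.
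\end{remark}

\begin{thebibliography}{ELMV12}

\bibitem[BBK]{BBK} V.~Blomer, F.~Brumley and I.~Khayutin, \emph{The mixing conjecture under GRH}, arXiv:2212.06280.

\bibitem[BDL26]{BDL} S.~Bettin, S.~Drappeau and J.~Lee, \emph{Central values of additive twists of automorphic $L$-series}, preprint, 2026.

\bibitem[BG20]{BG} M.~Bj\"orklund and A.~Gorodnik, \emph{Central limit theorems for group actions which are exponentially mixing of all orders}, J. Anal. Math. \textbf{141} (2020).

\bibitem[CHH88]{CHH} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).

\bibitem[CN25]{CN} P.~Constantinescu and A.~C.~Nordentoft, \emph{Non-vanishing of geodesic periods of automorphic forms}, Geom. Funct. Anal. (2025).

\bibitem[CS21]{CS} S.~Cantrell and R.~Sharp, \emph{A central limit theorem for periodic orbits of hyperbolic flows}, Dyn. Syst. \textbf{36} (2021).

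\bibitem[Duk88]{Duk} W.~Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988).

\bibitem[ELMV12]{ELMV} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel and A.~Venkatesh, \emph{The distribution of closed geodesics on the modular surface, and Duke's theorem}, Enseign. Math. \textbf{58} (2012).

\bibitem[GJ78]{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978).

\bibitem[IK04]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem[Kha19]{Kha} I.~Khayutin, \emph{Joint equidistribution of CM points}, Ann. of Math. \textbf{189} (2019).

\bibitem[Kim26]{Kim} K.-S.~Kim, \emph{Mixing of ring class packets on quaternionic quotients}, arXiv:2612.43346.

\bibitem[KL26]{KL} T.~Kim and J.~Lee, \emph{Fixed denominator central limit theorems}, arXiv:2612.32020.

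\bibitem[KS03]{KS} H.~Kim and P.~Sarnak, \emph{Refined estimates towards the Ramanujan and Selberg conjectures}, J. Amer. Math. Soc. \textbf{16} (2003), 175--181.

\bibitem[Lal87]{Lal} S.~P.~Lalley, \emph{Distribution of periodic orbits of symbolic and Axiom A flows}, Adv. in Appl. Math. \textbf{8} (1987).

\bibitem[MR23]{MR} B.~Mazur and K.~Rubin, \emph{Arithmetic conjectures suggested by the statistical behavior of modular symbols}, Exp. Math. \textbf{32} (2023).

\bibitem[MV06]{MV} Ph.~Michel and A.~Venkatesh, \emph{Equidistribution, $L$-functions and ergodic theory: on some problems of Yu.~Linnik}, Proceedings of the ICM, Madrid, 2006, vol.~II.

\bibitem[Nor21]{Nor} A.~C.~Nordentoft, \emph{Central values of additive twists of cuspidal $L$-functions}, J. Reine Angew. Math. \textbf{776} (2021).

\bibitem[Pop06]{Pop} A.~Popa, \emph{Central values of Rankin $L$-series over real quadratic fields}, Compos. Math. \textbf{142} (2006).

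\bibitem[PR18]{PR} Y.~N.~Petridis and M.~S.~Risager, \emph{Arithmetic statistics of modular symbols}, Invent. Math. \textbf{212} (2018).

\bibitem[ST19]{ST} K.~Soundararajan and J.~Thorner, \emph{Weak subconvexity without a Ramanujan hypothesis}, Duke Math. J. \textbf{168} (2019).

\bibitem[Z]{Z} The quasi-Riemann hypothesis (a zero-free half-plane for Dirichlet $L$-functions), 2026. Quoted from \cite{Kim}, where it is reference [Z] and is applied in Lemma~4.1.

\end{thebibliography}

\end{document}
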